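\documentclass[a4paper,11pt]{scrartcl}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\txte}{\textnormal{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Stationary spin-glass freezing on non-reciprocal networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Glauber dynamics for the Sherrington--Kirkpatrick model with asymmetric couplings, where $J_{ij}$ and $J_{ji}$ have correlation $\tau$. A prediction from the 1980s says that any amount of asymmetry destroys spin-glass freezing at every positive temperature. We prove that this fails for the stationary state, for every $\tau\in(0,1)$. At low temperature the stationary autocorrelation stays close to one for a time exponential in the number of spins. The proof uses a local operator norm criterion for stability on networks. It combines this criterion with a steering mechanism that is created by the asymmetry. We also show that the mixing time is exponentially large but violates the Arrhenius law, and we discuss the limitations of the approach.
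\end{abstract}

\section{Introduction}

We consider $N$ Ising spins on a random weighted network, in which the influence of node $j$ on node $i$ differs from the influence of $i$ on $j$. For a configuration $x\in\{\pm1\}^N$, the \emph{local field} and the \emph{stability} of spin $i\in[N]:=\{1,\dots,N\}$ are
\[
h_i(x):=\sum_{j\ne i}J_{ij}x_j,\qquad s_i(x):=x_ih_i(x).
\]
\emph{Glauber dynamics} at inverse temperature $\beta>0$ is the Markov chain $(\sigma(k))_{k\ge0}$ which, in the state $x$, picks a uniformly random site $i$ and flips it with probability
\begin{equation}\label{eq:glauber}
\frac{1}{1+\txte^{2\beta s_i(x)}}.
\end{equation}
One unit of physical time consists of $N$ steps. In the \emph{asymmetric Sherrington--Kirkpatrick (SK) model}, $J_{ii}=0$ and the pairs $(J_{ij},J_{ji})_{i<j}$ are independent centered Gaussian vectors with
\begin{equation}\label{eq:J}
\E J_{ij}^2=\E J_{ji}^2=\frac1N,\qquad \E J_{ij}J_{ji}=\frac\tau N.
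\end{equation}
The chain has a unique stationary law $\pi$. For $\tau=1$ it is the SK Gibbs measure. For $\tau<1$ detailed balance fails and no tractable formula for $\pi$ is available. Let $d(x,y)$ be the fraction of sites at which $x$ and $y$ differ, and let $q(x,y):=1-2d(x,y)$ be their overlap. Freezing of the stationary state is measured by the \emph{Edwards--Anderson parameter}
\begin{equation}\label{eq:EA}
q_{\mathrm{EA}}(\tau,\beta):=\liminf_{t\to\infty}\liminf_{N\to\infty}\E\,\E_\pi\, q\big(\sigma(0),\sigma(\lfloor tN\rfloor)\big).
\end{equation}

Asymmetric spin glasses were introduced as models of neural networks \cite{Par86,HGS87}. Crisanti and Sompolinsky \cite{CS87} solved a spherical version and found that asymmetry of any strength removes the spin-glass phase. For the Ising model \eqref{eq:glauber} they solved the mean-field equations at $\tau=0$. From simulations they concluded that at positive temperature the autocorrelation decays to zero for every strength of the asymmetry \cite{CS88}. See \cite{GL26} for a recent account of the spherical case.

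Whether this picture is right for Ising spins has remained unclear. For $\tau>0$ the zero-temperature dynamics has exponentially many fixed points on average \cite{GRY88}. Later simulations found aging at weak asymmetry \cite{IM97}. The heuristic closest to our result is due to Cugliandolo, Kurchan, Le Doussal and Peliti \cite{CKLP97}. They argued, for a related family of models, that finite systems get caught in traps which the mean-field equations overlook.

The published rigorous theory of such dynamics mainly describes the limit $N\to\infty$ on bounded time intervals. We refer to \cite{BG95,Gru96,Mac20,DLZ19} and to the recent quantitative results in \cite{AH26}. These do not determine $\pi$ at low temperature. For $\tau=1$, Sellke \cite{Sel25} deduced exponentially slow mixing from the existence of \emph{gapped states}, in which almost all stabilities exceed a positive constant \cite{MSS24,DGZ23}. Slow mixing alone says nothing about \eqref{eq:EA}, because the traps might carry no stationary mass. Without reversibility, one has to compare the time needed to find a trap with the time needed to leave it.

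In this work we carry out this comparison. Our first step resembles the stability argument of Kuehn and W\"ohrer \cite{KW23} for McKean--Vlasov equations on networks. They average a relative entropy over the nodes and bound the interaction by an operator norm. This gives decay when the relaxation at each node dominates. Their smallness condition has no chance of holding globally at low temperature. However, the norm of $J$ on small sets of nodes is small, so a drift argument for the distance $d$ can be run locally and at every scale. It identifies a class of \emph{frozen} configurations, and shows that the dynamics quickly becomes either frozen or \emph{marginal}. We then use the asymmetry to show that marginal configurations have exponentially small stationary mass.\\

\noindent\textbf{General assumption:} We fix $\tau\in(0,1)$. All parameters are fixed before $N\to\infty$, and we omit integer parts. ``With high probability'' (w.h.p.) refers to $J$. The symbols $\P_x$ and $\P_\pi$ denote the law of the chain for given $J$. The positive constants $c,C$ depend at most on $\tau$, unless stated otherwise.

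\subsection{Main results of the paper}
The central statement is Theorem~\ref{thm:main}. Let $\eps>0$ and let $\beta$ be large. Then the stationary chain keeps overlap at least $1-\eps$ with its initial configuration for exponentially many steps, except with exponentially small probability. In particular,
\[
\lim_{\beta\to\infty}q_{\mathrm{EA}}(\tau,\beta)=1\qquad\text{for every }\tau\in(0,1).
\]
Corollary~\ref{cor:mix} adds that $N^{-1}\log t_{\mathrm{mix}}$ lies between $c\log\beta$ and $o(\beta)$.

\subsection{Structure of the paper}
Section~\ref{sec:local} gives the local stability argument. Section~\ref{sec:gapped} constructs gapped states and shows that they trap the chain for $\beta^{cN}$ steps. In Section~\ref{sec:nonrec} we steer the chain from any marginal configuration into such a trap. This succeeds with probability at least $\txte^{-aN}$, where $a$ does not depend on $\beta$. Section~\ref{sec:main} proves the main results and discusses their limitations.

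\section{Local stability}\label{sec:local}

\subsection{Local stability via operator norm bounds}
Fix a configuration $y$ and consider the product state in which spin $i$ has law proportional to $\txte^{\beta y_i\sigma_i}$. With respect to this state, the node-averaged relative entropy of \cite{KW23} takes the value
\[
\hat H(x|y)=2\beta\,d(x,y)+\log(1+\txte^{-2\beta})
\]
at the point mass in $x$. We work directly with $d(\cdot,y)$. We write $|\cdot|_2$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $J_{A,B}$ for the submatrix with rows $A$ and columns $B$. The following standard bound plays a role similar to that of the numerical radius in \cite{KW23}. Related estimates appear in the study of Hopfield networks \cite{KP88}.

\begin{lemma}\label{lem:norm}
Let $n(\rho):=C_0\sqrt{\rho\log(\txte/\rho)}$, where $C_0\ge1$ is a large absolute constant. W.h.p., $\|J_{A,B}\|\le n(\rho)$ for all $\rho\in(0,1]$ and all $A,B$ with $|A|,|B|\le\rho N$. Consequently, if $d(x,y)\le\rho$, then
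\begin{align}
\sum_{i\in A}|h_i(x)-h_i(y)|^2&\le4n(\rho)^2d(x,y)N&&\text{for }|A|\le\rho N,\label{eq:l2}\\
\#\{i:|h_i(x)-h_i(y)|\ge\eta\}&\le\frac{4n(\rho)^2}{\eta^2}\,d(x,y)N&&\text{for }\eta>2n(\rho).\label{eq:count}
\end{align}
\end{lemma}

\begin{proof}
Let $G$ be a centered Gaussian $k\times k$ matrix with $\operatorname{Var}(u^TGv)\le2/N$ for all unit vectors $u,v$. Two $\frac14$-nets of the sphere give
\begin{equation}\label{eq:net}
\P(\|G\|\ge t)\le81^k\txte^{-Nt^2/16}.
\end{equation}
We apply this with $t=n(k/N)$ to the at most $(\txte N/k)^{2k}$ submatrices of size $k$, and sum over $k$. As $n$ is increasing, the norm bound and \eqref{eq:l2} follow. For $x\ne y$, \eqref{eq:l2} shows that the set in \eqref{eq:count} has no subset of size $d(x,y)N$. Hence \eqref{eq:l2} applies to the whole set.
\end{proof}

From now on we work on the event of Lemma~\ref{lem:norm}. In particular, $\|J\|\le C_0$ and $\max|J_{ij}|\le n(1/N)\to0$.

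\begin{lemma}\label{lem:drift}
Suppose that $y_ih_i(x)\ge\eta/2>0$ for all but $\theta N$ sites. Then a step from $x$ increases $d(\cdot,y)$ with probability at most $\theta+\txte^{-\beta\eta}$. It decreases $d(\cdot,y)$ with probability at least $d(x,y)-\theta-\txte^{-\beta\eta}$.
\end{lemma}

\begin{proof}
By \eqref{eq:glauber}, the updated site $i$ receives the value $-y_i$ with probability at most $\theta+\txte^{-\beta\eta}$. It had this value before the update with probability $d(x,y)$.
\end{proof}

\begin{remark}
Suppose that $s_i(y)\ge\eta$ for all but $\theta_0N$ sites, that $d(x,y)\le\rho$ and that $4n(\rho)<\eta$. The proof above and \eqref{eq:count} give
\[
N\,\E_x\big[d(\sigma(1),y)-d(x,y)\big]\le-\Big(1-\frac{16\,n(\rho)^2}{\eta^2}\Big)d(x,y)+\theta_0+\txte^{-\beta\eta}.
\]
This resembles the entropy inequality in \cite{KW23}. It requires no symmetry of $J$.
\end{remark}

\subsection{Frozen and marginal configurations}
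Up to a logarithm, the condition $n(\rho)\ll\eta$ means $\rho\ll\eta^2$. This is the familiar pseudogap threshold of marginal stability \cite{MW15}. We leave some room in the exponent and put $\phi(\eta):=\eta^{2.04}$.

\begin{definition}
Given $\eta_0$ and $\beta\ge\eta_0^{-2}$, a configuration $x$ is called
\begin{itemize}
\item \emph{frozen} if $\#\{i:s_i(x)\le\eta\}\le50\phi(\eta)N$ for some $\eta\in[\beta^{-1/2},\eta_0]$;
\item \emph{marginal} if $\#\{i:|s_i(x)|\le\eta\}\ge\phi(\eta)N$ for all $\eta\in[\beta^{-1/2},\eta_0]$.
\end{itemize}
A spin is \emph{unstable} if its stability is negative.
\end{definition}

We always take $\eta_0$ so small that two properties hold for all $\eta\in[\beta^{-1/2},\eta_0]$. The first is $\txte^{-\beta\eta}\le\txte^{-1/\eta}\le\phi(\eta)$. The second is
\begin{equation}\label{eq:small}
d(x,x')\le1000\phi(\eta)\quad\Longrightarrow\quad\#\{i:|h_i(x)-h_i(x')|\ge\eta/2\}\le\phi(\eta)N.
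\end{equation}
It follows from \eqref{eq:count}, since $n(1000\phi(\eta))/\eta\to0$ as $\eta\to0$.

\begin{prop}\label{prop:frozen}
There is $c_\beta>0$, depending only on $\beta$, such that each of the following holds with $\P_x$-probability at least $1-\txte^{-c_\beta N}$.
\begin{enumerate}[label=(\roman*)]
\item If $x$ is frozen, the chain stays within distance $1000\phi(\eta_0)$ of $x$ for $\txte^{c_\beta N}$ steps.
\item For arbitrary $x$, the chain visits a frozen or a marginal configuration within $\beta^2N$ steps.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\eta$ be a scale at which $x$ is frozen, and write $\phi=\phi(\eta)\ge\beta^{-1.02}$. As long as $d(\sigma,x)\le1000\phi$, Lemma~\ref{lem:drift} applies with $\theta=51\phi$, by \eqref{eq:small}. If also $d(\sigma,x)\ge500\phi$, the distance increases with probability at most $52\phi$ and decreases with probability at least $448\phi$. By the gambler's ruin estimate, an excursion above $500\phi$ reaches $1000\phi$ with probability at most $C\,8^{-500\phi N}$. A union bound over its starting time proves (i).

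(ii) Let $u(x)$ be the fraction of unstable spins, and suppose that $x$ is neither frozen nor marginal. Then there is $\eta\in[\beta^{-1/2},\eta_0]$ such that, with $\phi=\phi(\eta)$, fewer than $\phi N$ sites have $|h_i(x)|\le\eta$, and $u(x)\ge49\phi$. Put $y_i:=\operatorname{sign}h_i(x)$. Almost surely no field vanishes, so $d(x,y)=u(x)$.

Consider the first $10\phi N$ flips. By \eqref{eq:small}, at each time in this period all but $2\phi N$ sites satisfy $y_ih_i(\sigma)\ge\eta/2$. In particular $|u(\sigma)-d(\sigma,y)|\le2\phi$. Moreover $d(\sigma,y)\ge39\phi$. By Lemma~\ref{lem:drift}, each step increases $d(\sigma,y)$ with probability at most $3\phi$ and decreases it with probability at least $36\phi$. By Chernoff's bound, with probability $1-\txte^{-c\phi N}$ these flips occur within $N$ steps and at most a quarter of them increase $d(\sigma,y)$. At the end, $u(\sigma)\le u(x)-5\phi+2\phi$.

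We repeat this as long as the configuration reached is neither frozen nor marginal. Each round lowers $u$ by at least $3\beta^{-1.02}$, so there are at most $\beta^2$ rounds.
\end{proof}

\section{Gapped states}\label{sec:gapped}

\subsection{Existence of gapped states}
For $\tau=1$ the next statement is due to \cite{MSS24,DGZ23}. Like these works, we use the second moment method, and we finish with a concentration argument in the manner of Frieze \cite{Fri90}. We do not need the largest possible gap. This allows us to choose an energy at which the second moment can be estimated by hand.

\begin{prop}\label{prop:gap}
There is $\gamma=\gamma(\tau)>0$ such that w.h.p.\ some configuration $y$ satisfies $s_i(y)\ge\gamma$ for all but $o(N)$ sites.
\end{prop}

\begin{proof}
\emph{Step 1: change of measure.} In this proof we give $J$ independent centered Gaussian diagonal entries of variance $(1+\tau)/N$, and use $h=Jx$. W.h.p.\ this changes all fields by $o(1)$. Let $J^s$ and $J^a$ be the symmetric and antisymmetric parts, and let $|\cdot|_F$ be the Frobenius norm. The density of $J$ is proportional to
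\[
\exp\Big(-\frac{N|J^s|_F^2}{2(1+\tau)}-\frac{N|J^a|_F^2}{2(1-\tau)}\Big),
\]
which is invariant under orthogonal conjugation. Take one or two orthonormal vectors $u_k$ and put $M_{kl}:=u_k^TJu_l$. The law of $(Ju_k)_k$ then has the density
\begin{equation}\label{eq:density}
C\exp\Big(N\kappa|M^s|_F^2-\frac{N\tau}{2(1-\tau)}|M^a|_F^2\Big),\qquad\kappa:=\frac{\tau}{2(1+\tau)}\in\big(0,\tfrac14\big),
\end{equation}
with respect to its law at $\tau=0$. At $\tau=0$ the rows of $J$ are independent.

\emph{Step 2: the moments.} For $p\in(0,1)$, let $\zeta,\zeta'$ be standard Gaussians with correlation $2p-1$. For $\gamma\ge0$ put
\[
P_\gamma(p):=\P(\zeta,\zeta'\ge\gamma),\qquad e_\gamma(p):=\E\big[\tfrac12(\zeta+\zeta')\,\big|\,\zeta,\zeta'\ge\gamma\big],\qquad\bar e_\gamma:=e_\gamma(\tfrac12).
\]
Let $\bar s(x):=N^{-1}\sum_is_i(x)$. At $\tau=0$, condition on $s_i(x)\ge\gamma$ for all $i$. By Chebyshev's inequality and the pigeonhole principle, some interval $I$ of length $1/N$, within $N^{-1/4}$ of $\bar e_\gamma$, contains $\bar s(x)$ with probability at least $1/(4N)$. Let $Z$ count the $x$ with $\bar s(x)\in I$ and $s_i(x)\ge\gamma$ for all $i$. By \eqref{eq:density},
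\begin{equation}\label{eq:first}
N^{-1}\log\E Z=\log2+\tfrac12\log P_\gamma(\tfrac12)+\kappa\bar e_\gamma^2+o(1).
\end{equation}
The limit is positive for small $\gamma$. So the pairs $x'=\pm x$ contribute at most $(\E Z)^2$ to $\E Z^2$.

Now let $x,x'$ agree exactly on a set $A$ of size $pN$, with $0<p<1$. Let $u_\pm$ be the unit vectors in the directions $x\pm x'$. Then $M_{++}$ and $M_{--}$ are the averages of $\frac12(s_i(x)+s_i(x'))$ over $A$ and over $A^c$. Moreover $\bar s(x)-\bar s(x')=4\sqrt{p(1-p)}\,M^s_{+-}$. If both configurations are counted, then
\[
|M^s_{+-}|\le N^{-1/2},\qquad pM_{++}+(1-p)M_{--}=\bar e_\gamma+o(1).
\]
At $\tau=0$, all $2N$ stabilities are at least $\gamma$ with probability $P_\gamma(p)^{pN}P_\gamma(1-p)^{(1-p)N}$. Given this event, $M_{++}$ and $M_{--}$ are independent. Conditioning a Gaussian vector on a convex set does not increase the variance of a linear functional \cite{BL76}, and the same holds after an exponential tilt. Thus the conditioned variable $\frac12(\zeta+\zeta')$ is sub-Gaussian with variance parameter $p$. It follows that $|M_{++}-e_\gamma(p)|\ge t$ has conditional probability at most $2\txte^{-Nt^2/2}$. The same is true for $|M_{--}-e_\gamma(1-p)|\ge t$.

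Since $\kappa<\frac12$, \eqref{eq:density} and Laplace's method bound the contribution of all such pairs to $\E Z^2$ by
\begin{equation}\label{eq:second}
\exp\Big(N\Big[\log2+\max_{w\in\R}\Theta_\gamma(p,w;\bar e_\gamma)+o(1)\Big]\Big).
\end{equation}
Here, with $m_+:=e(1+(1-p)w)$ and $m_-:=e(1-pw)$,
\begin{align*}
\Theta_\gamma(p,w;e):={}&p\log\frac{P_\gamma(p)}p+(1-p)\log\frac{P_\gamma(1-p)}{1-p}+\kappa(m_+^2+m_-^2)\\
&-\tfrac12\big(m_+-e_\gamma(p)\big)^2-\tfrac12\big(m_--e_\gamma(1-p)\big)^2.
\end{align*}
The error in \eqref{eq:second} is uniform for $p$ near $\frac12$. We may also relax the constraints to $s_i\ge0$. This gives \eqref{eq:second} with $\Theta_0(p,w;\bar e_\gamma)$, uniformly in all $p$, because $e_0$ is bounded. By \eqref{eq:first}, $(\E Z)^2$ has the exponential rate $\log2+\Theta_\gamma(\frac12,0;\bar e_\gamma)$.

\emph{Step 3: the case $\gamma=0$.} By symmetry let $p\ge\frac12$. Write $q=2p-1$ and $p=\sin^2(\pi t/2)$ with $t\in[\frac12,1)$. The Gaussian orthant formulas give
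\[
P_0(p)=\frac t2,\quad P_0(1-p)=\frac{1-t}2,\quad e_0(p)=\bar e_0\frac pt,\quad e_0(1-p)=\bar e_0\frac{1-p}{1-t},\quad\bar e_0^2=\frac2\pi.
\]
Put $a_1:=\frac{p-t}t$, $a_2:=\frac{p-t}{1-t}$, $X:=(1-p)a_1+pa_2$ and $S:=p^2+(1-p)^2\in[\frac12,1]$. The first two terms of $\Theta_0$ sum to at most $-\log2$, since relative entropy is nonnegative. We also multiply the last two terms by $4\kappa\le1$, which increases them. Expanding the squares gives
\begin{equation}\label{eq:Theta}
\Theta_0(p,w;\bar e_0)-\Theta_0(\tfrac12,0;\bar e_0)\le\frac{4\kappa}\pi\Big[(2X-q)w-\frac S2w^2-a_1^2-a_2^2\Big].
\end{equation}

We claim that $q/3\le X\le q$. As $0\le a_1\le a_2$, we have $X\le a_2=1-\frac{1-p}{1-t}\le q$. With $v=2t-1$ we have $q=\sin(\pi v/2)$ and
\[
X\ge\frac{a_1+a_2}2=\frac{q-v}{1-v^2}.
\]
The ratio $q/v=\frac\pi2\prod_{k\ge1}(1-\frac{v^2}{4k^2})$ is a convex function of $v^2\in[0,1]$. Its tangent at $v^2=1$ gives $q/v\ge\frac{3-v^2}2\ge\frac3{2+v^2}$. Hence $q-v\ge\frac q3(1-v^2)$, which proves the claim.

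The claim gives $|2X-q|\le X$, and the Cauchy--Schwarz inequality gives $a_1^2+a_2^2\ge X^2/S$. Since $X|w|\le\frac S3w^2+\frac{3X^2}{4S}$, the bracket in \eqref{eq:Theta} is at most $-\frac{w^2}{12}-\frac{q^2}{36}$.

\emph{Step 4: small $\gamma>0$.} The function $\max_w\Theta_\gamma(p,w;\bar e_\gamma)$ is smooth in $(\gamma,p)$ and symmetric about $p=\frac12$. At $p=\frac12$ the maximizer is $w=0$. By Step 3, its second derivative in $p$ is negative at $(\gamma,p)=(0,\frac12)$. So there is a fixed neighborhood of $\frac12$ on which, for all small $\gamma$, it is maximal at $p=\frac12$. Outside this neighborhood we use the relaxed bound. There Step 3 leaves a uniform margin, which persists for small $\gamma$ by continuity. Altogether $\E Z^2\le\txte^{o(N)}(\E Z)^2$, and so $\P(Z>0)\ge\txte^{-o(N)}$.

Finally, $\Gamma(J):=\min_xN^{-1/2}|(\gamma-s(x))_+|_2$ is $1$-Lipschitz for the Frobenius norm. Gaussian concentration gives $\P(|\Gamma-\E\Gamma|\ge t)\le2\txte^{-Nt^2/4}$. As $\Gamma=0$ when $Z>0$, we get $\E\Gamma\to0$. The claim follows with $\gamma/2$ in place of $\gamma$.
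\end{proof}

\subsection{Lifetime of gapped states}
We fix $\gamma$ and $y$ as in Proposition~\ref{prop:gap} for the rest of the paper. There is no energy function, so we cannot argue with an energy barrier. Instead we show that every doubling of the distance from $y$ has probability at most $\txte^{-cN}$, with the same $c$ at all scales. A site $i$ is \emph{exposed} along a path of configurations if $y_ih_i(x)<\gamma/2$ for some $x$ on the path.

\begin{lemma}\label{lem:exposed}
Let $\rho>0$ be small enough. Along any path of at most $\rho N$ single flips which starts within distance $\rho$ of $y$, at most $C\rho^2\log(1/\rho)N$ sites are exposed.
\end{lemma}

\begin{proof}
Let $x$ be the starting point. By \eqref{eq:count}, at most $C\rho^2\log(1/\rho)N$ sites have $s_i(y)<\gamma$ or $|h_i(x)-h_i(y)|\ge\gamma/4$.

Extend the path by constant steps until its length is a power of two, and subdivide it dyadically. Level $l\ge0$ has $2^l$ intervals. The endpoints of each are at distance at most $\rho_l:=2^{1-l}\rho$. Let $\eta_l:=2^{-l/4}\gamma/30$, so that $\sum_l\eta_l<\gamma/4$ and $\eta_l>2n(\rho_l)$. Every initial part of the path is a disjoint union of dyadic intervals of distinct levels. Hence the field of any further exposed site changes by at least $\eta_l$ across some interval of some level $l$. By \eqref{eq:count}, the number of such sites is at most
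\[
\sum_l2^l\,\frac{4n(\rho_l)^2\rho_lN}{\eta_l^2}\le C\rho^2N\sum_{l\ge0}2^{-l/2}\big(\log(1/\rho)+l\big).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:trap}
There is $c_*=c_*(\tau)>0$ such that the following holds for every small $\rho_0>0$ and all $\beta\ge\beta_1(\tau,\rho_0)$. If $d(x,y)\le\rho_0/2$, then with $\P_x$-probability $1-o(1)$, uniformly in $x$, the chain stays within distance $\rho_0$ of $y$ for $\beta^{c_*N}$ steps.
\end{prop}

\begin{proof}
Let $\rho\in[\beta^{-1/2},\rho_0]$. Start the chain at distance $\rho/2$ from $y$ and stop it at distance $\rho$ or $\rho/4$. Call a flip \emph{outward} if it increases the distance. Call it \emph{thermal} if in addition $y_ih_i(\sigma)\ge\gamma/2$ at that moment. By Lemmas~\ref{lem:drift} and~\ref{lem:exposed}, each step decreases the distance with probability at least $\rho/8$. It increases the distance with probability at most $C\rho^2\log(1/\rho)+\txte^{-\beta\gamma}$. Given the past, the next flip is therefore outward with probability at most $\sqrt\rho$, and thermal with probability at most $8\txte^{-\beta\gamma}/\rho$.

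Let $f:=c_1N/\log(1/\rho)$. Cut the first $f$ flips into blocks of $\rho N$ flips. If $c_1=c_1(\tau)\le1$ is small, Lemma~\ref{lem:exposed} shows that at most $\rho N/4$ sites are exposed during these flips. To reach distance $\rho$, at least $\rho N/2$ distinct sites must flip outward. Reaching it within $f$ flips thus requires $\rho N/4$ thermal flips. For large $\beta$ this has probability at most
\[
2^N\big(8\txte^{-\beta\gamma}/\rho\big)^{\rho N/4}\le\txte^{-N}.
\]
If the chain is not stopped within $f$ flips, then at least $(f-\rho N)/2\ge f/3$ of them are outward. This has probability at most $2^f\rho^{f/6}\le\rho^{f/12}=\txte^{-c_1N/12}$. Hence the chain is stopped at distance $\rho$ with probability at most $\theta:=\txte^{-c_1N/13}$.

Now consider the levels $2^{-j}\rho_0$ for $0\le j\le K+1$, where $K:=\lceil\frac12\log\beta\rceil$. For large $\beta$ they all exceed $\beta^{-1/2}$. By the gambler's ruin estimate, from level $j$ the chain reaches level $0$ before level $K+1$ with probability at most $(2\theta)^j$. Therefore the probability of reaching level $0$ from $x$ within $T$ steps is at most $2\theta+T(2\theta)^K$. We take $c_*=c_1/30$.
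\end{proof}

\section{Non-reciprocal interaction patterns}\label{sec:nonrec}

\begin{definition}
A set of configurations is \emph{accessible from $x$ at cost $a$} if the chain started at $x$ visits it within $aN$ steps with probability at least $\txte^{-aN}$.
\end{definition}

Costs add, by the strong Markov property. We obtain costs that do not depend on $\beta$ by flipping only unstable spins. If we name at least $\theta N$ unstable spins, then by \eqref{eq:glauber} the next step flips one of them with probability at least $\theta/2$.

For a small parameter $\mu>0$ we use the notation
\begin{equation}\label{eq:par}
m:=\mu N,\qquad\Lambda:=\log(1/\mu),\qquad\lambda:=\Lambda^{1/3}\sqrt\mu,\qquad r:=\mu/\Lambda.
\end{equation}
``Small'' means below a threshold that depends only on $\tau$. For a configuration $z$ we put $J^z_{ij}:=z_iJ_{ij}z_j$. For fixed $z$, the matrices $J^z$ and $J$ have the same law.

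\subsection{Existence of motors}
A motor consists of two groups of spins. Flipping the first group drives the second one to flip, and flipping the second drives the first one back.

\begin{definition}
A \emph{motor} for $z$ is a pair of disjoint sets $B_1,B_2$, with sizes in $[0.99m,m]$, such that on $B=B_1\cup B_2$
\begin{equation}\label{eq:motor}
J^z_{B,B}=\frac\lambda m\big(\one_{B_2}\one_{B_1}^T-\one_{B_1}\one_{B_2}^T\big)+E,
\end{equation}
where $\|E\|\le\lambda/1000$ and $|(E\one_{B_a})_i|\le\lambda/100$ for all $i\in B$ and $a=1,2$.
\end{definition}

\begin{lemma}\label{lem:motor}
Let $\mu$ be small. W.h.p., for every $z$ and all disjoint sets $S_1,S_2$ of size at least $\mu^{0.99}N$, there is a motor for $z$ with $B_1\subset S_1$ and $B_2\subset S_2$.
\end{lemma}

\begin{proof}
We select rows and columns greedily, as one does for submatrices with large average (cf.\ \cite{GaLi18}). To cover all $z,S_1,S_2$ at once, we need many independent attempts.

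\emph{Step 1: independent attempts.} Let $\zeta,\zeta'$ be standard Gaussians with correlation $\tau$. Since $\tau<1$,
\[
p_0:=\P\big(|\zeta-\Lambda^{1/3}|\le1,\ |\zeta'+\Lambda^{1/3}|\le1\big)\ge\txte^{-C\Lambda^{2/3}}.
\]
Put $k:=\lceil\Lambda\rceil$ and $k':=\lceil2k/p_0\rceil$. Choose a prime $p\in[\mu^{-1/300},2\mu^{-1/300}]$, so that $p\ge k+k'$.

Cut the first elements of $S_1$ into cells of size $m/k$, labeled by $\{1,\dots,k\}\times\mathbb Z_p$. Cut those of $S_2$ into cells of the same size, labeled by $\{k+1,\dots,k+k'\}\times\mathbb Z_p$. This uses at most $4pm/p_0\le\mu^{0.99}N$ sites. There are at most $\exp(C\Lambda pm/p_0)$ choices for these sites and the signs of $z$ on them. Fix one choice.

Let $\tilde J$ be $J^z$ with the entries inside each cell set to zero. The difference is block diagonal, so $\|J^z-\tilde J\|\le n(\mu/k)\le C\sqrt\mu$ on the event of Lemma~\ref{lem:norm}. Two distinct lines $\{(t,at+a')\}_t$, with $a,a'\in\mathbb Z_p$, share at most one cell. Hence the restrictions of $\tilde J$ to the $p^2$ lines are independent.

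\emph{Step 2: one attempt.} A line meets $S_1$ in a set $B_1$ of size $m$. It meets $S_2$ in a set $V$ of size at least $2m/p_0$. For $j\in V$ put
\[
X_j:=\sum_{i\in B_1}\tilde J_{ji},\qquad Y_j:=\sum_{i\in B_1}\tilde J_{ij}.
\]
These pairs are independent copies of $\sqrt\mu(\zeta,\zeta')$. With probability at least $1-\txte^{-m/4}$, at least $m$ sites satisfy $|X_j-\lambda|\le\sqrt\mu$ and $|Y_j+\lambda|\le\sqrt\mu$. Let $B_2$ consist of the first $m$ of them.

Condition on $(X,Y)$. For $i\in B_1$ and $j\in B_2$, the entries $\tilde J_{ji}$ and $\tilde J_{ij}$ have means $X_j/m$ and $Y_j/m$. All other entries of $\tilde J_{B,B}$ have mean zero. The mean is therefore within $2\sqrt\mu$, in norm, of the first term in \eqref{eq:motor}. Conditioning does not increase Gaussian variances. By \eqref{eq:net}, the centered part has norm at most $13\sqrt\mu$ with probability at least $1-\txte^{-m}$.

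All lines fail with probability at most $\txte^{-p^2m/5}$. As $p\gg\Lambda/p_0$, the union bound applies. We obtain \eqref{eq:motor} with $|B_1|=|B_2|=m$ and $\|E\|\le C\sqrt\mu\le\lambda/1000$.

\emph{Step 3: removing bad rows.} Let $Q,Q'\subset B$ have size at most $fm$, where $f\le1$. By Step 2 and Lemma~\ref{lem:norm},
\[
\|E_{Q',Q}\|\le\min\big\{C\sqrt\mu,\ n(f\mu)+f\lambda\big\}\le\omega\lambda f^{1/8},\qquad\omega:=C\Lambda^{-1/12}.
\]
For the last inequality, bound the second entry by $C\sqrt{\mu\Lambda}f^{1/4}$ and take the geometric mean.

Let $Q_0:=B$. For $l\ge0$, let $Q_{l+1}$ be the set of $i\in B\setminus(Q_1\cup\dots\cup Q_l)$ with
\[
|(E\one_{Q_l\cap B_a})_i|>2^{-l}\lambda/200\qquad\text{for some }a\in\{1,2\}.
\]
We claim that $|Q_l|\le f_lm$ for $l\ge1$, where $f_l:=2^{-8l}$. For $l=1$ this follows from $\|E\|\le C\sqrt\mu$. Suppose that it holds for $l$ and fails for $l+1$. Then $Q_l\neq\emptyset$, so $f_lm\ge1$, and there is $Q'\subset Q_{l+1}$ with $f_{l+1}m<|Q'|\le f_lm$. But
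\[
|Q'|\,\frac{4^{-l}\lambda^2}{200^2}\le\|E_{Q',Q_l}\|^2|Q_l|\le\omega^2\lambda^24^{-l}f_lm,
\]
which is impossible for small $\omega$. This proves the claim.

We delete the at most $m/255$ sites of $\bigcup_{l\ge1}Q_l$. In every remaining row, the sum of $E$ over the remaining part of $B_a$ has modulus at most $\sum_{l\ge0}2^{-l}\lambda/200=\lambda/100$.
\end{proof}

\subsection{Steering the dynamics}
A motor acts on other spins through a Hebbian choice of which of its own spins to flip first. The next lemma makes this choice available.

\begin{lemma}\label{lem:control}
Let $\rho$ be small and $L:=\lceil\log^2(1/\rho)\rceil$. W.h.p.\ the following holds for every $z$ and all disjoint sets $R,D^1,\dots,D^L$ with $\rho N/2\le|R|\le\rho N$ and $|D^l|\le\rho N/L$. More than half of the sets $D=D^l$ satisfy
\begin{equation}\label{eq:good}
\#\big\{j\in R:z_j(J_{D,R}^Tu)_j\ge N^{-1/2}\big\}\ge|R|/8\qquad\text{for all unit vectors }u\in\R^D.
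\end{equation}
For such $D$, the set $J_{D,R}[-\frac12,\frac12]^R$ contains the centered ball of radius $|R|/(16\sqrt N)$.
\end{lemma}

\begin{proof}
Fix the sets and the signs on $R$. The vectors $\sqrt Nz_jJ_{D,\{j\}}$, $j\in R$, are independent standard Gaussians. Each half-space $\{\xi:u^T\xi\ge1\}$ has probability greater than $\frac18+\frac1{30}$.

We use the Vapnik--Chervonenkis inequality \cite[Ch.~12--13]{DGL96}. For $k\ge V$ independent samples and a class of sets of VC dimension at most $V$, some empirical frequency deviates from its mean by more than $t$ with probability at most $8(\txte k/V)^V\txte^{-kt^2/32}$. Half-spaces in $\R^D$ have VC dimension $|D|+1$. So \eqref{eq:good} fails with probability at most $\txte^{-c\rho N}$, independently for the $L$ sets. At least half of them fail with probability at most $2^L\txte^{-c\rho NL/2}$. There are only $\exp(C\rho N\log(1/\rho))$ choices of sets and signs, so the union bound applies.

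The last claim holds because the support function of this convex set is $\frac12|J_{D,R}^Tu|_1$.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $\mu$ be small, let $b\ge\mu^{1/4}$, and put $g:=(\mu/(40b\Lambda))^2$. W.h.p.\ the following holds for every $\beta$, every $z$ and all disjoint sets $S_1,S_2,P$ with $|S_a|\ge\mu^{0.99}N$ and $|P|\ge rN$. Suppose that
\[
|s_i(z)+\lambda|\le\tfrac\lambda4\ \text{ on }S_1,\qquad|s_i(z)-\lambda|\le\tfrac\lambda4\ \text{ on }S_2,\qquad s_i(z)\le b\ \text{ on }P.
\]
Consider the configurations that differ from $z$ at $gN$ sites of $P$, at no more than $gN/4$ sites of $S_1\cup S_2$, and nowhere else. They are accessible from $z$ at cost $5\mu\log(32/g)$.
\end{lemma}

\begin{proof}
We describe at most $5m$ steps. In each of them we name at least $gN/16$ unstable spins, any of which may be the one that flips. Take a motor $(B_1,B_2)$ from Lemma~\ref{lem:motor}. Let $F\subset B$ denote the set of its sites that currently differ from $z$. Outside $B$ we will flip only $gN$ sites of $P$. Note that $g\le\mu^{3/2}$.

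\emph{Step 1: the strokes.} We move $F$ approximately through the cycle
\[
\emptyset\to B_1\to B\to B_2\to\emptyset.
\]
In each of these four strokes one block is active and the other one is left unchanged. Let $T$ be the target of the current stroke. Suppose that $F\triangle T$ has at most $gN/8$ sites in the passive block and $k\ge gN/8$ sites in the active block. We claim that
\begin{equation}\label{eq:stroke}
\text{all but }\frac k{1000}+\frac{gN}{100}\text{ of these $k$ spins are unstable.}
\end{equation}
For $i\in B_1$, \eqref{eq:motor} gives
\[
z_ih_i(\sigma)=\Big[s_i(z)+\frac{2\lambda}m|F\cap B_2|-2(E\one_T)_i\Big]-2\big(E(\one_F-\one_T)\big)_i+\xi_i,
\]
where $\xi_i$ is the contribution of the flipped sites of $P$. For $i\in B_2$, the middle term in the bracket is replaced by $-\frac{2\lambda}m|F\cap B_1|$.

The set $F$ contains either at most $0.01m$ or at least $0.98m$ sites of the passive block. Also $2|(E\one_T)_i|\le0.04\lambda$. So on the active block the bracket is below $-\lambda/2$ in the first two strokes and above $\lambda/2$ in the last two. These are the signs that make the $k$ spins unstable. The second term has modulus at least $\lambda/4$ on at most $128k\|E\|^2/\lambda^2\le k/1000$ sites. By \eqref{eq:count}, $|\xi_i|\ge\lambda/4$ on at most $64n(g)^2\lambda^{-2}gN\le gN/100$ sites. This proves \eqref{eq:stroke}.

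\emph{Step 2: acting on $P$.} Put $\nu:=(\mu/40b)^2=g\Lambda^2$. The set $P$ contains $\lceil\Lambda^2\rceil$ disjoint sets of size $\nu N$. Apply Lemma~\ref{lem:control} with $\rho=\mu$, $R=B_1$ and $u=z|_D/\sqrt{\nu N}$. We find $D\subset P$ of size $\nu N$ such that at least $m/10$ sites $j\in B_1$ satisfy $\sum_{i\in D}J^z_{ij}\ge\sqrt\nu$.

We begin the first stroke by flipping $m/20$ of these sites. By \eqref{eq:stroke}, at least $m/40$ choices are available at each step. This lowers the stability of $i\in D$ by $p_i:=2\sum_{j\in F}J^z_{ij}$. By the choice of the sites and by \eqref{eq:l2},
\[
\sum_{i\in D}p_i\ge\frac{m\sqrt\nu}{10}=4b\nu N,\qquad\sum_{i\in D}p_i^2\le C\mu^2\Lambda N.
\]
By the Cauchy--Schwarz inequality, the number of $i\in D$ with $p_i\ge2b$ is at least
\[
\frac{(2b\nu N)^2}{C\mu^2\Lambda N}\ge\frac{c\nu N}\Lambda\ge3gN.
\]
These spins now have stability at most $-b$, and we flip $gN$ of them. By \eqref{eq:count}, at any time during these flips at most $gN$ fields have moved by $b$ or more. So at least $gN$ choices remain at each step.

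\emph{Step 3: completing the cycle.} We finish the first stroke and carry out the other three. Each stroke ends when $k\le gN/8$. Until then, \eqref{eq:stroke} provides at least $k/2\ge gN/16$ choices. At the end $|F|\le gN/4$. We have used at most $4m+gN\le5m$ steps.
\end{proof}

\begin{definition}
Let $W\subset[N]$. A configuration $z$ is \emph{$(\mu,W)$-soft} if, for each choice of sign, at least $3\mu^{0.99}N$ sites $i\in W$ satisfy $|s_i(z)\pm\lambda|\le\lambda/8$. We write $\mathcal B_W(z,\rho)$ for the set of configurations that are within distance $\rho$ of $z$ and agree with $z$ outside $W$.
\end{definition}

\begin{corollary}\label{cor:track}
In the setting of Lemma~\ref{lem:cycle}, let $z$ be $(\mu,W)$-soft. Suppose that
\begin{equation}\label{eq:fields}
\#\{i\in W:|h_i(x)|>b\}\le rN
\end{equation}
for every $x\in\mathcal B_W(z,8r)$. Then $\mathcal B_W(z,2r)$ is accessible from every such $x$ at cost $45(r\mu/g)\log(32/g)$.
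\end{corollary}

\begin{proof}
Let $2r<d(x,z)\le8r$. By \eqref{eq:fields}, the sites where $x$ and $z$ differ contain a set $P$ of size $rN$ on which $s_i(x)\le b$.

For each sign take $3\mu^{0.99}N$ sites from the definition of softness. Discard those with $x_i\ne z_i$ and those with $|h_i(x)-h_i(z)|>\lambda/8$. By \eqref{eq:l2}, we discard at most
\[
8rN+C\,n(3\mu^{0.99})^2\,\frac{rN}{\lambda^2}\le8rN+C\Lambda^{-2/3}\mu^{0.99}N\le2\mu^{0.99}N
\]
sites. Thus Lemma~\ref{lem:cycle} applies at $x$. It changes only sites of $W$ and lowers the distance to $z$ by at least $3g/4$. At most $9r/g$ repetitions are needed.
\end{proof}

\subsection{Leaving marginal configurations}
It remains to find a path of soft configurations. We obtain it by random rounding. For $v\in[-1,1]^N$ put $\Delta(v):=N^{-1}\sum_j(1-v_j^2)$, which is a concave function of $v$. Let $U_1,\dots,U_N$ be independent and uniform on $[-1,1]$. Define $z(v)$ by $z_j(v):=\operatorname{sign}(v_j-U_j)$, so that $\E z(v)=v$.

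\begin{lemma}\label{lem:round}
Fix $\Delta_0>0$. W.h.p.\ the following holds uniformly over all $v$ with $\Delta(v)\ge\Delta_0$, all $A\subset[N]$ and all intervals $I$. With probability $1-o(1)$ over $U$,
\[
\#\{i\in A:s_i(z(v))\in I\}=\sum_{i\in A}\P\Big(z_i(v)\big[(Jv)_i+\sqrt{\Delta(v)}\,\zeta\big]\in I\Big)+o(N),
\]
where $\zeta$ is an independent standard Gaussian.
\end{lemma}

\begin{proof}
Let $K_{ij}:=J_{ij}^2-1/N$ for $i\ne j$, and $K_{ii}:=0$. In $\E\operatorname{tr}(KK^T)^2$ the terms with four distinct indices vanish. So this expectation is $O(1/N)$, and $\|K\|=o(1)$ w.h.p.

Given $J$, the vector $h(z(v))$ has mean $Jv$ and covariance $\Sigma:=J\operatorname{diag}(1-v_j^2)J^T$. The bound on $K$ shows that $\Sigma_{ii}=\Delta(v)+o(1)$ for all but $o(N)$ sites. Since $|\Sigma|_F^2\le C_0^4N$, we have $\Sigma_{ik}=o(1)$ for all but $o(N^2)$ pairs. Recall that $\max|J_{ij}|\to0$. For the remaining pairs, the Lindeberg central limit theorem shows that $z_i$, $z_k$, $h_i-(Jv)_i$ and $h_k-(Jv)_k$ are asymptotically independent. The last two are asymptotically Gaussian with variance $\Delta(v)$. All errors are uniform in $v$. The count therefore has the stated mean and variance $o(N^2)$.
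\end{proof}

\begin{prop}\label{prop:melt}
For all small $\eta_0,\rho_0>0$ there is $a=a(\tau,\eta_0,\rho_0)$ such that, for every sufficiently large $\beta$, the following holds w.h.p. The set $\{d(\cdot,y)\le\rho_0/2\}$ is accessible from every marginal configuration at cost $a$.
\end{prop}

\begin{proof}
Fix a small $\delta_0\le\eta_0^4$, independent of $\beta$. Put $\delta_k:=2^{-k}\delta_0$, and choose $K\ge1$ with $\delta_K\in[1/\beta,2/\beta)$. The preceding lemmas will be used for finitely many parameter values, which do not depend on $N$ or on the starting point.

Let $x$ be marginal, and put $W_k:=\{i:|h_i(x)|\le\delta_k^{1/4}/2\}$. Then $W_{k+1}\subset W_k$. Marginality gives $|W_k|\ge2\delta_kN$ for $k\le K$.

\emph{Step 1: mean configurations.} Let $L_k:=\lceil\log^2(1/\delta_k)\rceil$. For $k=K,\dots,0$ we construct sets $R_k,D_k$ and vectors $v^k$ with the following properties:
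\begin{itemize}
\item $R_k\subset W_k$ has size $\delta_kN$, $v^k=x$ outside $R_k$, and $|v^k_j|\le\frac12$ on $R_k$;
\item $D_k$ has size $\delta_k^{1.02}N/(2L_k)$, and on $D_k$ we have $|h_i(x)|\le\sqrt{\delta_k}$ and $(Jv^k)_i=0$;
\item if $k<K$, then $Jv^k$ also vanishes on a set $D'_k\subset D_{k+1}$ of size $|D_{k+1}|/L_k\ge\delta_k^{1.03}N$.
\end{itemize}
Set $D_{K+1}:=\emptyset$ and write $\delta=\delta_k$. By marginality there is a set $A$ of size $\delta^{1.02}N/2$, disjoint from $D_{k+1}$, on which $|h_i(x)|\le\sqrt\delta$. Choose $R_k\subset W_k\setminus(A\cup D_{k+1})$ of size $\delta N$. Split $A$ and $D_{k+1}$ into $L_k$ equal parts each, and let $D^l$ be the union of their $l$-th parts.

Let $\tilde x$ be $x$ with the entries in $R_k$ set to zero. By Lemma~\ref{lem:norm},
\[
\sum_l\big|(J\tilde x)|_{D^l}\big|_2^2\le2\delta^2N+2n(\delta)^2\delta N\le C\delta^2\log(1/\delta)N.
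\]
More than half of the $D^l$ satisfy \eqref{eq:good} with $R=R_k$. One of these therefore has $|(J\tilde x)|_{D^l}|_2\le\delta\sqrt N/16$. By Lemma~\ref{lem:control}, we can fill in the entries on $R_k$ with values in $[-\frac12,\frac12]$ so that $Jv^k=0$ on $D^l$. We take $D_k:=D^l\cap A$ and $D'_k:=D^l\cap D_{k+1}$.

\emph{Step 2: the path.} We define a list of stages $(v,\mu,b,W)$, with $r$ as in \eqref{eq:par}.
\begin{enumerate}[label=(\alph*)]
\item For $k=K-1,\dots,0$, move $v$ along the segment from $v^{k+1}$ to $v^k$. Use $\mu=\delta_k^{1.1}$, $b=\delta_k^{1/4}$ and $W=W_k$.
\item Keep $v=v^0$ and halve $\mu$ repeatedly, down to a small value $\mu_*=\mu_*(\tau,\delta_0,\rho_0)$.
\item With $\mu=\mu_*$, move $v$ along the segment from $v^0$ to $(1-\rho_0/2)y$.
\end{enumerate}
In (b) and (c) we use $W=[N]$ and $b=C_0/\sqrt r$. Segments are traversed in increments of $\ell^1$-norm at most $2rN$. The $k$-th segment in (a) needs at most $C\delta_k/r$ stages.

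We claim that, with probability $1-o(1)$ over $U$, the configuration $z(v)$ is $(\mu,W)$-soft at every stage. On the $k$-th segment in (a), write $\delta=\delta_k$. There $\frac38\delta\le\Delta(v)\le\frac32\delta$, and $Jv=0$ on $D'_k\subset W_k$. For $\mu\le\delta^{1.1}$ we have $\lambda\le\sqrt\delta$. By Lemma~\ref{lem:round}, each of the two windows around $\pm\lambda$ contains at least
\[
c\,\delta^{1.03}N\frac{\lambda}{\sqrt\delta}\ge c\,\delta^{0.53}\mu^{1/2}N\ge3\mu^{0.99}N
\]
stabilities. Here we used $\mu^{0.49}\le\delta^{0.539}$. This covers (a) and (b).

In (c), $\Delta(v)$ is bounded below in terms of $\delta_0$ and $\rho_0$. At least $N/2$ sites have $|(Jv)_i|\le2C_0$. So each window contains at least $c(\delta_0,\rho_0)\sqrt{\mu_*}N$ stabilities, which suffices for small $\mu_*$. This proves the claim.

We fix a realization of $U$ for which the claim holds. By the law of large numbers we may also assume two further properties. Consecutive configurations $z(v)$ are at distance at most $2r$, and the last one is within distance $\rho_0/3$ of $y$.

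\emph{Step 3: following the path.} In (b) and (c), \eqref{eq:fields} follows from $\|J\|\le C_0$. In (a), all relevant configurations $x'$ are within distance $2\delta$ of $x$. By \eqref{eq:count},
\begin{equation}\label{eq:fieldsa}
\#\{i\in W_k:|h_i(x')|>\delta^{1/4}\}\le C\delta^{3/2}\log(1/\delta)N\le rN.
\end{equation}

We first pass from $x$ to $\mathcal B_W(z(v^K),2r)$, with the parameters of the first stage. We do so by flipping sites that disagree with $z(v^K)$. By \eqref{eq:fieldsa}, until we arrive at least $rN$ of them have $|h_i|\le1$. Each step thus succeeds with probability at least $\frac r2\txte^{-2\beta}$. At most $\delta_KN\le2N/\beta$ steps are needed, so the cost is at most $5$ for large $\beta$. This is the only place where we may flip stable spins.

Next we apply Corollary~\ref{cor:track} at each stage in turn. Between stages the set $W$ does not shrink, and $r$ decreases by a factor of at most $3$. Each stage therefore starts within distance $6r+2r=8r$ of its target, as required. The $k$-th segment in (a) costs at most
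\[
C\,\frac{\delta_k}r\cdot\frac{r\mu}g\log\frac{32}g\le C\,\frac{\delta_kb^2}\mu\Lambda^3\le C\delta_k^{0.4}\log^3(1/\delta_k).
\]
The sum of these costs is bounded independently of $K$. The costs of (b) and (c) do not depend on $\beta$. For small $\mu_*$ we end within distance $\rho_0/3+2r\le\rho_0/2$ of $y$.
\end{proof}

\section{The stationary state}\label{sec:main}

\subsection{Freezing at low temperature}

\begin{theorem}\label{thm:main}
Consider Glauber dynamics \eqref{eq:glauber} with couplings \eqref{eq:J} and any $\tau\in(0,1)$. For every $\eps>0$ there is $\beta_0(\tau,\eps)<\infty$ with the following property. For each $\beta\ge\beta_0$ there is $c=c(\tau,\eps,\beta)>0$ such that, w.h.p.,
\[
\P_\pi\Big(q\big(\sigma(0),\sigma(k)\big)\ge1-\eps\ \text{ for all }k\le\txte^{cN}\Big)\ge1-\txte^{-cN}.
\]
In particular, $q_{\mathrm{EA}}(\tau,\beta)\ge1-\eps$.
\end{theorem}

\begin{proof}
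Choose a small $\eta_0<\gamma/2$ with $4000\phi(\eta_0)\le\eps$. Let $\mathcal M$ be the set of marginal configurations. By Lemma~\ref{lem:exposed}, a configuration within distance $\rho_0$ of $y$ has at most $C\rho_0^2\log(1/\rho_0)N$ sites with $|s_i|\le\eta_0$. Choose $\rho_0$ so small that this is less than $\phi(\eta_0)N$. Then no such configuration is marginal.

Let $a$ be given by Proposition~\ref{prop:melt}. As $a$ does not depend on $\beta$, we can take $\beta$ so large that $T:=\beta^{c_*N}\ge\txte^{(a+2)N}$.

Let $\mathcal E_k$ be the event that $\sigma(k)\in\mathcal M$ and that the chain avoids $\mathcal M$ during the next $T$ steps. The events $\mathcal E_1,\dots,\mathcal E_T$ are disjoint. By stationarity, $\P_\pi(\mathcal E_k)\le1/T$ for every $k$.

Now start from any point of $\mathcal M$. By Propositions~\ref{prop:melt} and~\ref{prop:trap}, with probability at least $\frac12\txte^{-aN}$ the chain comes within distance $\rho_0/2$ of $y$ by time $aN$, and then avoids $\mathcal M$ for $T$ steps. In that case $\mathcal E_k$ occurs for some $k\le aN$. Hence
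\[
\pi(\mathcal M)\le\frac{2\txte^{aN}(aN+1)}T\le\txte^{-N}.
\]

Except with exponentially small probability, the stationary chain therefore avoids $\mathcal M$ up to time $k_0:=\beta^2N$. By Proposition~\ref{prop:frozen}, it then visits a frozen configuration by time $k_0$. It stays within distance $1000\phi(\eta_0)$ of this configuration for $\txte^{c_\beta N}$ steps. On this event,
\[
q\big(\sigma(k_0),\sigma(k_0+k)\big)\ge1-4000\phi(\eta_0)\ge1-\eps\qquad\text{for all }k\le\txte^{c_\beta N}-k_0.
\]
By stationarity we may replace $k_0$ by $0$.
\end{proof}

For symmetric couplings a gapped state is surrounded by an energy barrier of order $N$; see \cite{Sel25}. This leads to the Arrhenius bound $t_{\mathrm{mix}}\ge\txte^{c\beta N}$ for large $\beta$. Here $t_{\mathrm{mix}}$ is the worst-case number of steps needed to come within total variation distance $\frac14$ of $\pi$. For $\tau\in(0,1)$ the dependence on $\beta$ is different.

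\begin{corollary}\label{cor:mix}
For every $\eps>0$ and all sufficiently large $\beta$, w.h.p.
\[
c_*\log\beta\le\frac1N\log t_{\mathrm{mix}}\le\eps\beta.
\]
\end{corollary}

\begin{proof}
The dynamics is invariant under $x\mapsto-x$. By Proposition~\ref{prop:trap}, the chains started at $y$ and at $-y$ stay in disjoint sets for $\beta^{c_*N}$ steps, with probability $1-o(1)$. This gives the lower bound.

For the upper bound, suppose that the chain differs from a given target at $k$ sites. At least $k/2$ of them have $|h_i|\le C\sqrt{N/k}$. One of these flips next with probability at least $\frac k{4N}\exp(-C\beta\sqrt{N/k})$. Multiplying over $k$ shows that a target at distance at most $2\delta$ is accessible at cost $C+C\beta\sqrt\delta$.

For arbitrary $x$, follow the segment from $(1-2\delta)x$ to $(1-2\delta)y$ as in part (c) of the proof of Proposition~\ref{prop:melt}. That part does not use marginality. Use the preceding estimate at both ends. This shows that $\{y\}$ is accessible from $x$ at cost $a:=a(\tau,\delta)+C\beta\sqrt\delta$.

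A step from $y$ stays at $y$ with probability at least $\frac13$. Hence $\P_x(\sigma(aN)=y)\ge(3\txte)^{-aN}$ for every $x$. Doeblin's criterion gives $t_{\mathrm{mix}}\le\txte^{3aN}$. Choose $\delta$ small and then $\beta$ large.
\end{proof}

\subsection{Limitations of the approach}
\begin{enumerate}[label=(\roman*)]
\item Theorem~\ref{thm:main} concerns the stationary state, in which time is sent to infinity before $N$. Dynamical mean-field theory from a random initial condition takes the limits in the opposite order. We do not decide whether correlations decay in that regime. If they do, the theorem shows that at low temperature this regime is a transient.
\item The value of $\beta_0$ is far from optimal, and it is not uniform as $\tau\to0$ or $\tau\to1$. The condition $\tau>0$ is needed in Proposition~\ref{prop:gap}. The condition $\tau<1$ is needed in Lemma~\ref{lem:motor}.
\item The gapped state $y$ serves only as a benchmark. We do not determine which traps carry the stationary mass, nor the true growth in $\beta$ of the exponent in Corollary~\ref{cor:mix}.
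\item The proofs of Proposition~\ref{prop:gap} and Lemma~\ref{lem:motor} use that the couplings are Gaussian.
\end{enumerate}

\subsection*{Conclusion}
For every correlation $\tau\in(0,1)$, the stationary state of the asymmetric SK model is frozen at low temperature. A localized operator norm criterion reduces the question to the stationary mass of marginal configurations. From these, the asymmetry lets the chain find a gapped state at a cost that stays bounded as the temperature falls. The cost of leaving a gapped state diverges. The comparison uses no formula for the stationary law, so it may also be useful for other non-reversible dynamics on random networks.

\begin{thebibliography}{99}\small
\bibitem{AH26} M.~Arnese and K.~Hu. Quantitative propagation of chaos and universality for asymmetric Langevin spin glass dynamics. arXiv:2604.05234, 2026.
\bibitem{BG95} G.~Ben Arous and A.~Guionnet. Large deviations for Langevin spin glass dynamics. \emph{Probab. Theory Related Fields}, 102:455--509, 1995.
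\bibitem{BL76} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. \emph{J. Funct. Anal.}, 22:366--389, 1976.
\bibitem{CS87} A.~Crisanti and H.~Sompolinsky. Dynamics of spin systems with randomly asymmetric bonds: Langevin dynamics and a spherical model. \emph{Phys. Rev. A}, 36:4922, 1987.
\bibitem{CS88} A.~Crisanti and H.~Sompolinsky. Dynamics of spin systems with randomly asymmetric bonds: Ising spins and Glauber dynamics. \emph{Phys. Rev. A}, 37:4865--4874, 1988.
\bibitem{CKLP97} L.~F. Cugliandolo, J.~Kurchan, P.~Le Doussal, and L.~Peliti. Glassy behaviour in disordered systems with nonrelaxational dynamics. \emph{Phys. Rev. Lett.}, 78:350, 1997.
\bibitem{DGZ23} Y.~Dandi, D.~Gamarnik, and L.~Zdeborov\'a. Maximally-stable local optima in random graphs and spin glasses: phase transitions and universality. arXiv:2305.03591, 2023.
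\bibitem{DLZ19} A.~Dembo, E.~Lubetzky, and O.~Zeitouni. Universality for Langevin-like spin glass dynamics. arXiv:1911.08001, 2019.
\bibitem{DGL96} L.~Devroye, L.~Gy\"orfi, and G.~Lugosi. \emph{A Probabilistic Theory of Pattern Recognition}. Springer, 1996.
\bibitem{Fri90} A.~M. Frieze. On the independence number of random graphs. \emph{Discrete Math.}, 81:171--175, 1990.
\bibitem{GaLi18} D.~Gamarnik and Q.~Li. Finding a large submatrix of a Gaussian random matrix. \emph{Ann. Statist.}, 46, 2018.
\bibitem{GL26} O.~Garc\'es and D.~Levis. Fluctuation-dissipation violations in mean-field non-reciprocal spin glasses. arXiv:2607.25782, 2026.
\bibitem{Gru96} M.~Grunwald. Sanov results for Glauber spin-glass dynamics. \emph{Probab. Theory Related Fields}, 106:187--232, 1996.
\bibitem{GRY88} H.~Gutfreund, J.~D. Reger, and A.~P. Young. The nature of attractors in an asymmetric spin glass with deterministic dynamics. \emph{J. Phys. A}, 21:2775, 1988.
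\bibitem{HGS87} J.~Hertz, G.~Grinstein, and S.~Solla. Irreversible spin glasses and neural networks. In \emph{Heidelberg Colloquium on Glassy Dynamics}, Lecture Notes in Physics 275, pages 538--546. Springer, 1987.
\bibitem{IM97} G.~Iori and E.~Marinari. On the stability of the mean-field spin glass broken phase under non-Hamiltonian perturbations. \emph{J. Phys. A}, 30:4489, 1997.
\bibitem{KP88} J.~Koml\'os and R.~Paturi. Convergence results in an associative memory model. \emph{Neural Networks}, 1:239--250, 1988.
\bibitem{KW23} C.~Kuehn and T.~W\"ohrer. Global stability for McKean--Vlasov equations on large networks. arXiv preprint, 2023.
\bibitem{Mac20} J.~MacLaurin. An emergent autonomous flow for mean-field spin glasses. arXiv:2003.06741, 2020.
\bibitem{MSS24} D.~Minzer, A.~Sah, and M.~Sawhney. On perfectly friendly bisections of random graphs. \emph{Ann. Probab.}, 52, 2024.
\bibitem{MW15} M.~M\"uller and M.~Wyart. Marginal stability in structural, spin, and electron glasses. \emph{Annu. Rev. Condens. Matter Phys.}, 6:177--200, 2015.
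\bibitem{Par86} G.~Parisi. Asymmetric neural networks and the process of learning. \emph{J. Phys. A}, 19:L675--L680, 1986.
\bibitem{Sel25} M.~Sellke. Exponentially slow mixing of the low temperature SK model. arXiv:2511.22621, 2025.
\end{thebibliography}

\end{document}
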